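\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times,framed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\bn}{\bits^n}
\newcommand{\E}{\operatorname{{\bf E}}}
\renewcommand{\Pr}{\operatorname{{\bf Pr}}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\scale}{\mathrm{scale}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}

\title{Deterministic Approximate Counting for Juntas of Low-Degree\\
Polynomial Threshold Functions in Time Polynomial in $n$ and $1/\epsilon$}
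\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a function $f(x)=g(\sign(q_1(x)),\dots,\sign(q_k(x)))$, where $g$ is an arbitrary Boolean function and the $q_i$ are degree-$d$ polynomials over $\bn$. For every fixed $d$ we show how to compute $\Pr_x[f(x)=1]$ \emph{deterministically}, up to an additive $\pm\eps$, in time
\[
\poly(n,1/\eps)\cdot(\log(1/\eps))^{O(k)}.
\]
For $d=2$, De, Diakonikolas and Servedio had obtained time $\poly(n)\cdot 2^{(1/\eps)^{2^{O(k)}}}$. They highlighted the problem of achieving time $\poly(n/\eps)$ for a single polynomial threshold function (PTF) of constant degree. To our knowledge this was open even for degree 2, and the case $k=1$ of our result settles it for every constant degree. The same bound holds over Gaussian inputs.

There are two ingredients. One is a greedy algorithm that estimates the mean of a positive definite function of degree-$d$ polynomials by solving polynomially many instances of the same problem in degree $d-1$. The other is a structural lemma: outside a set of measure $\eps$, the values of a degree-$d$ polynomial on the cube occupy only $(d\log(1/\eps))^{O(d)}$ dyadic scales, whatever its coefficients are. The same ideas give an explicit pseudorandom generator for functions of $k$ PTFs of constant degree $d$ over $\bn$, with seed length $O(\log^d n\cdot(\log(n/\eps)+k\log\log(1/\eps)))$.
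\end{abstract}

\section{Introduction}

The fraction of inputs that satisfy a given circuit is easy to estimate by random sampling. Doing the same without randomness is one of the basic tasks of derandomization, and since the work of Ajtai and Wigderson \cite{AW85} it has been pursued one class of functions at a time. The benchmark set by sampling is an additive error of $\eps$ in time polynomial in $1/\eps$ and in the size of the input. Deterministic algorithms meet this benchmark for rather few classes, among them halfspaces \cite{GKM+11} and constant-degree polynomials over $\mathbb{F}_2$ \cite{Vio09}.

This paper is about \emph{polynomial threshold functions} (PTFs). A degree-$d$ PTF is a function $\sign(q(x))$, where $q$ is a real polynomial of degree at most $d$ on $\bn$ and $\sign(z)$ is $1$ for $z\ge0$ and $-1$ otherwise. A \emph{$k$-junta} of PTFs is an arbitrary Boolean function of $k$ of them. Satisfiability is NP-hard already for one PTF of degree 2, so additive error is the appropriate goal.

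De, Diakonikolas and Servedio \cite{DDS14} gave a deterministic counting algorithm for $k$-juntas of degree-2 PTFs with running time
\begin{equation}\label{eq:old}
\poly(n)\cdot 2^{(1/\eps)^{2^{O(k)}}}.
\end{equation}
In the introduction to that paper they pose the problem of matching the sampling benchmark, that is, of achieving time $\poly(n/\eps)$, for one PTF of constant degree. We solve this problem, and we do so for juntas as well.

\subsection{Our main result.}

Here and below $n,d,k\geq1$ and $0<\eps\le1/4$, and asymptotic notation hides only absolute constants unless $d$ is said to be fixed.

\begin{theorem}[Deterministic approximate counting over $\bn$]\label{thm:main}
There is a deterministic algorithm that takes as input a function $g:\bits^k\to\bits$, degree-$d$ polynomials $q_1,\dots,q_k$ in $n$ variables with $b$-bit integer coefficients, and a parameter $\eps$, and outputs $v\in[0,1]$ with
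\[
\Bigl|\Pr_{x\sim\bn}[g(\sign(q_1(x)),\dots,\sign(q_k(x)))=1]-v\Bigr|\le\eps .
\]
Its running time is
\begin{equation}\label{eq:time}
\poly(b)\cdot(n/\eps)^{O(2^d)}\cdot(d\log(1/\eps))^{O(2^d dk)}.
\end{equation}
In particular, for $d=2$ (or any fixed $d$) the running time is $\poly(n,b,1/\eps)\cdot(\log(1/\eps))^{O(k)}$.
\end{theorem}

Fix $d$ and suppose that $b\le\poly(n)$. Since $(\ln(1/\eps))^K\le K!/\eps$, the running time is at most $2^{O(k\log k)}\cdot\poly(n/\eps)$, where the polynomial does not depend on $k$. It is polynomial in $n$ when $\eps=1/\poly(n)$ and $k=O(\log n/\log\log n)$. For constant $\eps$ it is $\poly(n,2^k)$, which is polynomial in the length of the input if $g$ is given by its truth table. By comparison, (\ref{eq:old}) is polynomial in $n$ only if $1/\eps\le\poly(\log n)$ and $k=O(\log\log\log n)$.

The Gaussian version of the problem reduces to the Boolean one. The next theorem improves the bound $\poly(n)\cdot2^{\poly(2^k/\eps)}$ that is proved in \cite{DDS14} for $d=2$.

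\begin{theorem}[Deterministic approximate counting over Gaussians]\label{thm:gauss}
Theorem~\ref{thm:main} remains true, with a running time of the form (\ref{eq:time}), when $x$ is drawn from $N(0,1)^n$. The polynomials need not be multilinear.
\end{theorem}

Our counting algorithm inspects the polynomials it is given. At the price of polylogarithmic factors, its analysis can be made oblivious, and this yields a pseudorandom generator (PRG).

\begin{theorem}[A PRG for juntas of PTFs]\label{thm:prg}
There is an explicit generator with output in $\bn$ that $\eps$-fools every $k$-junta of degree-$d$ PTFs and has seed length
\[
2^{O(d)}\cdot\binom{\lceil\log n\rceil+d}{d}\cdot\bigl(\log(n/\eps)+k\log\log(1/\eps)\bigr).
\]
\end{theorem}

For one PTF of fixed degree $d$ the seed length is $O(\log^dn\cdot\log(n/\eps))$. As far as we know, no seed length polylogarithmic in both $n$ and $1/\eps$ was previously available over $\bn$ for any $d\ge2$.

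\medskip

\noindent{\bf Previous work.}
For a single degree-2 PTF, De, Diakonikolas and Servedio \cite{DDS13} achieved time $\poly(n)\cdot2^{\poly(1/\eps)}$ over $\bn$ and time $\poly(n/\eps)$ over Gaussians. The best dependence on $\eps$ that we know of for the Boolean problem with a fixed polynomial in $n$ comes from the PRG of Kane and Rao \cite{KR18}. Its seed length is $O(\log n+(1/\eps)^{o(1)})$, which gives time $\poly(n)\cdot2^{(1/\eps)^{o(1)}}$. For a single PTF of degree $d$, De and Servedio \cite{DS14} achieved time $O_{d,\eps}(1)\cdot\poly(n^d)$ with a very large leading factor, and Servedio and Tan \cite{ST21} gave a general method for converting Gaussian counting algorithms into Boolean ones. Degree-$d$ PTFs over $\bn$ are fooled with seed length $(d/\eps)^{O(d)}\log n$ by Meka and Zuckerman \cite{MZ13}, and with seed length $2^{O(\sqrt{d\log n})}\log^2(1/\eps)$ by Kabanets and Lu \cite{KL18}.

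For functions of several PTFs there are PRGs of seed length $\poly(k/\eps)\log n$ for intersections of degree-2 PTFs \cite{DKN10}, and of seed length $\poly(kd/\eps)\log n$ for arbitrary juntas over Gaussian space \cite{YZ25}. As counting algorithms these take time $n^{\poly(1/\eps)}$ even for fixed $k$ and $d$. Much more is known when $d=1$ \cite{GOWZ10,GKM18}, including seed lengths polylogarithmic in $k$ for special outer functions \cite{OST22,QYZZ26}. The recent generators of Chattopadhyay et al.\ \cite{CHL+26} fool low-degree polynomials that are themselves Boolean-valued, a class that does not contain the PTFs.

We note three limits of our results. The exponent of $n$ in (\ref{eq:time}) is $O(2^d)$, so for a single PTF with $\eps$ fixed and $d$ a large constant, the exponent $O(d)$ of \cite{DS14} is better. For fixed $\eps$ and $k=1$, the seeds of \cite{MZ13,KR18} are shorter than ours. Finally, we do not know whether $(\log(1/\eps))^{O(k)}$ can be replaced by $2^{O(k)}$ for all $\eps$.

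\subsection{Techniques.}

The algorithms of \cite{DDS13,DDS14,DS14} pass to Gaussian space through a regularity lemma and an invariance principle, and they enumerate the leaves of a decision tree whose depth is at least polynomial in $1/\eps$. We stay on the cube and use neither tool. We first (i) solve the counting problem for positive definite functions of polynomials, and then (ii) express a junta of PTFs approximately as a short sum of such functions. Theorem~\ref{thm:prg} comes from (iii) an oblivious version of the first step.

\paragraph{Step (i): Positive definite functions.}
Let $p$ be a tuple of degree-$d$ polynomials and let $K(z)=\E_\omega[e^{\ii\langle\omega,z\rangle}]$ be a characteristic function. To estimate $\E_x[K(p(x))]$ we build a list of $m=\poly(n/\eps)$ assignments, one coordinate at a time. In each round every partial assignment $u$ on the list receives one more bit. By Cauchy--Schwarz, the error caused by these choices is at most the norm of a signed average of $m$ vectors in a Hilbert space. Greedy signs make this norm $O(1/\sqrt m)$, provided that we know the inner products of the vectors. The inner products turn out to be combinations of quantities
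\[
\E_y[K(p(u,y)-p(u',y))],
\]
where $y$ ranges over the unassigned variables. The monomials of degree $d$ in $y$ cancel in the difference. So we face the original problem, with the same $K$, in degree $d-1$, and we solve it recursively.

Greedy vector balancing is classical (see \cite{Spe94}). It was applied to kernels by Karnin and Liberty \cite{KL19}, and kernel herding \cite{CWS10} is a close relative. Lowering the degree by Cauchy--Schwarz is familiar from multiparty communication \cite{BNS92} and from PRGs for polynomials over finite fields \cite{BV10,Vio09}. What we add is the observation that these two ideas form a closed recursion.

\paragraph{Step (ii): Decomposing by scale.}
The sign function is not positive definite. On the integers, however, it is a signed sum of piecewise linear bumps, one for each dyadic scale, and each bump is a combination of two translates of positive definite functions. (Gopalan, Kane and Meka \cite{GKM18} treat halfspaces through a Fourier expansion in a similar spirit.) A polynomial can take values at $\poly(n)$ different scales, so multiplying out $k$ such sums would put $k$ into the exponent of $n$.

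We avoid this by showing that few scales matter: at most $O((r+1)^{4d})$ scales are each attained with probability about $2^{-r}$ (Lemma~\ref{lem:scales}). For the proof we restrict the polynomial to a random embedded cube of dimension $r^2$, of the kind used by Peres \cite{Per04}. On this cube a counting argument shows that only $O((r+1)^{4d})$ scales occur at all. Hypercontractivity shows that the embedded cube is a good enough sample to transfer this bound back. Lovett, Wu and Zhang \cite{LWZ20} use hypercontractivity in a related way to compress decision lists. The algorithm finds the relevant $k$-tuples of scales by a prefix search in the style of Kushilevitz and Mansour \cite{KM93}.

\paragraph{Step (iii): The generator.}
We follow the recursion of Nisan \cite{Nis92}, which doubles the output length at each level by pairwise independent sampling. The one substantial change is that the right half of the output is multiplied coordinatewise by the output of a generator for degree $d-1$, much as generators are added together in \cite{BV10,Vio09}. The squared error made on the left half is a combination of degree-$(d-1)$ tests of the right half. The extra factor fools these tests, even though both halves use the same hash functions.

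\subsection{Organization.}

Section~\ref{sec:prelim} fixes notation and lists the facts we quote. Sections~\ref{sec:estimate} and~\ref{sec:decomp} carry out Steps (i) and (ii), and Section~\ref{sec:count} combines them to prove Theorems~\ref{thm:main} and~\ref{thm:gauss}. The generator is in Section~\ref{sec:prg}. The proof of the lemma on scales is deferred to Section~\ref{sec:scales}.

\section{Notation, Definitions and Background}\label{sec:prelim}

\paragraph{Polynomials and generators.}
Logarithms are to base 2, and $\ii=\sqrt{-1}$. ``Degree $d$'' means degree at most $d$. Polynomials on the cube are written in multilinear form. A degree-$d$ polynomial in $n$ variables has at most $(n+1)^d$ monomials. Unless stated otherwise, expectations over strings are with respect to the uniform distribution, and $U,U'$ denote independent uniform strings. We write $x\odot y$ for the coordinatewise product.

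A random string $X$ \emph{$\eps$-fools} a Boolean function $f$ if $|\Pr[f(X)=1]-\Pr[f(U)=1]|\le\eps$. A generator $\eps$-fools $f$ if its output on a uniform seed does. It is \emph{explicit} if it is computable in time polynomial in $n$ and the seed length.

\paragraph{Tent kernels.}
Let $T(z)=\max\{1-|z|,0\}$. The \emph{tent kernel} with positive integer widths $\Delta_1,\dots,\Delta_k$ is the function
\[
K(z)=\prod_{i=1}^kT(z_i/\Delta_i),\qquad z\in\R^k.
\]
The function $T$ is the characteristic function of the probability density $(1-\cos\omega)/(\pi\omega^2)$ \cite[Chapter XV]{Fel71}. Taking independent rescaled copies gives the following.

\begin{fact}\label{fact:tent}
For each tent kernel $K$ there is a random vector $\omega\in\R^k$ with $K(z)=\E_\omega[e^{\ii\langle\omega,z\rangle}]$ for all $z\in\R^k$.
\end{fact}

\paragraph{Probabilistic tools.}
For $\rho\in[-1,1]$, a pair $(x,x')$ of strings in $\bn$ is \emph{$\rho$-correlated} if $x$ is uniform and the bits $x_ix'_i$ have mean $\rho$ and are independent of each other and of $x$.

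\begin{theorem}[Small-set expansion, {\cite[Chapter 9]{OD14}}]\label{thm:sse}
If $A\subseteq\bn$ has measure $\mu$ and $(x,x')$ is $\rho$-correlated, then $\Pr[x\in A\text{ and }x'\in A]\le\mu^{2/(1+|\rho|)}$.
\end{theorem}

This is usually stated for $\rho\ge0$. The general case follows because the probability equals $\sum_S\rho^{|S|}\widehat{1_A}(S)^2$, which does not decrease when $\rho$ is replaced by $|\rho|$.

\begin{theorem}[Berry--Esseen, {\cite[Chapter XVI]{Fel71}}]\label{thm:be}
For $x\sim\bits^N$, the distribution function of $(x_1+\dots+x_N)/\sqrt N$ is everywhere within $3/\sqrt N$ of that of $N(0,1)$.
\end{theorem}

For $s\le s'$ we use the standard pairwise independent family of functions $\{0,1\}^s\to\{0,1\}^{s'}$, given by $u\mapsto\alpha u+\beta$ over $\mathbb{F}_{2^{s'}}$. A member of it is described by $2s'$ bits.

\medskip

\noindent{\bf The model.}
Running times count bit operations, and all of our computations are exact over the rationals. Reducing an accuracy parameter by a factor of at most 2, we may assume that its reciprocal is an integer.

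\section{Estimating tent kernels of degree-$d$ polynomials}\label{sec:estimate}

The goal of this section is the following theorem, which is the engine of the counting algorithm.

\begin{theorem}\label{thm:estimate}
Let $K$ be a tent kernel on $\R^k$ and let $p=(p_1,\dots,p_k)$ be a tuple of degree-$d$ polynomials over $\bn$. Suppose that the widths and the coefficients are $b$-bit integers, and let $0<\delta<1$. Then the deterministic procedure {\bf Estimate} outputs a number within $\pm\delta$ of $\E_x[K(p(x))]$ in time $\poly(k,b)\cdot(2n/\delta)^{O(2^d)}$.
\end{theorem}

The kernel $K$ is the same in all recursive calls, so we omit it from the list of arguments.

\begin{framed}
\noindent{\bf Estimate}$(p,d,\delta)$

\smallskip
\noindent{\bf Input:} a $k$-tuple $p$ of degree-$d$ polynomials in $n$ variables; $\delta$ with $1/\delta$ an integer.

\noindent{\bf Output:} a $\pm\delta$ approximation to $\E_x[K(p(x))]$.

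\begin{enumerate}
\item If $d=0$ or $n=0$ then $p$ is a constant vector; output $K(p)$.
\item Set $m=2n^2/\delta^2$, and let each of $u_1,\dots,u_m$ be the empty string.
\item For $t=1,\dots,n$:
\begin{enumerate}
\item For $j\in[m]$ and $s\in\bits$, form the tuple $P_{j,s}(y)=p(u_j,s,y)$ of polynomials in $y\in\bits^{n-t}$.
\item For $1\le j'<j\le m$, compute
\[
\widetilde\Gamma_{jj'}=\frac14\sum_{s,s'\in\bits}ss'\cdot\text{\bf Estimate}(P_{j,s}-P_{j',s'},\,d-1,\,1/m).
\]
\item For $j=1,\dots,m$ in turn, choose $s_j\in\bits$ so that $s_j\sum_{j'<j}s_{j'}\widetilde\Gamma_{jj'}\le0$.
\item For each $j$, append $s_j$ to $u_j$.
\end{enumerate}
\item Output $\frac1m\sum_{j=1}^mK(p(u_j))$.
\end{enumerate}
\end{framed}

The recursive calls are legitimate because of the next claim, which we will use again in Section~\ref{sec:prg}.

\begin{claim}\label{claim:drop}
If $q(x,y)$ has degree $d\geq1$, then for any fixed $u,u'$ the polynomial $q(u,y)-q(u',y)$ has degree $d-1$ in $y$.
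\end{claim}

\begin{proof}
Monomials of $q$ that contain no $x$-variable cancel. Each of the others contains at most $d-1$ of the $y$-variables.
\end{proof}

\subsection{Correctness of {\bf Estimate}.}

We use induction on $d$. The output is exact if $d=0$ or $n=0$, so assume $d,n\ge1$. For $0\le t\le n$ let $u_j^{(t)}$ be the value of $u_j$ after $t$ rounds of Step 3, and put
\[
V_t=\frac1m\sum_{j=1}^m\E_{y\sim\bits^{n-t}}\bigl[K(p(u_j^{(t)},y))\bigr].
\]
Then $V_0$ is the quantity we want and $V_n$ is the output. So correctness follows from the next lemma.

\begin{lemma}\label{lem:round}
For each $t\in[n]$ we have $|V_t-V_{t-1}|\le\delta/n$.
\end{lemma}

\begin{proof}
Consider round $t$. Let $\omega$ be as in Fact~\ref{fact:tent}, let $y$ be uniform and independent of $\omega$, and define complex random variables
\[
D_j=\tfrac12\bigl(e^{\ii\langle\omega,P_{j,1}(y)\rangle}-e^{\ii\langle\omega,P_{j,-1}(y)\rangle}\bigr),\qquad j\in[m].
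\]
They satisfy $|D_j|\le1$. The $j$-th term of $V_{t-1}$ is the average of $\E_y[K(P_{j,s}(y))]$ over $s\in\bits$, and the $j$-th term of $V_t$ is its value at $s=s_j$. Hence
\begin{equation}\label{eq:step}
V_t-V_{t-1}=\frac1m\sum_{j}s_j\cdot\tfrac12\E_y\bigl[K(P_{j,1}(y))-K(P_{j,-1}(y))\bigr]=\frac1m\E\Bigl[\sum_js_jD_j\Bigr].
\end{equation}
By Fact~\ref{fact:tent} again,
\[
\Gamma_{jj'}:=\E[D_j\overline{D_{j'}}]=\frac14\sum_{s,s'\in\bits}ss'\,\E_y\bigl[K(P_{j,s}(y)-P_{j',s'}(y))\bigr].
\]
In particular $\Gamma_{jj'}$ is real. Claim~\ref{claim:drop} and the induction hypothesis give $|\Gamma_{jj'}-\widetilde\Gamma_{jj'}|\le1/m$ for $j'<j$. Therefore
\[
\E\Bigl[\Bigl|\sum_js_jD_j\Bigr|^2\Bigr]
=\sum_j\Gamma_{jj}+2\sum_{j'<j}s_js_{j'}\Gamma_{jj'}
\le m+2\sum_js_j\sum_{j'<j}s_{j'}\widetilde\Gamma_{jj'}+\frac{m(m-1)}m\le2m,
\]
where the last inequality holds by the choice of signs in Step 3(c). Applying Cauchy--Schwarz to (\ref{eq:step}) gives $|V_t-V_{t-1}|\le\sqrt{2m}/m=\delta/n$.
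\end{proof}

\subsection{Running time of {\bf Estimate}.}

Define the \emph{size} of an invocation with $n$ variables and accuracy $\delta$ to be $2n^2/\delta$. An invocation of size $R$ has $m\le R^2$, and it makes at most $2nm^2\le R^5$ recursive calls. Each of these has size at most $2n^2m=R^2$. So if the top invocation has size $R\geq2$, an invocation at depth $i$ has size at most $R^{2^i}$. Invocations at depth $d$ make no calls, and the total number of invocations is at most
\[
\prod_{i=0}^{d-1}\bigl(1+R^{5\cdot2^i}\bigr)\le R^{5\cdot2^d}.
\]
The sum of the absolute values of the coefficients of a polynomial does not grow under restriction, so it at most doubles from one depth to the next. All coefficients thus have $b+O(d\log(n+1))$ bits. Each invocation returns an average of at most $R^{2^{d}}$ values of $K$ at integer points, and these values have the common denominator $\prod_i\Delta_i$. The calls made in one round share the same parameters, and hence their outputs share a denominator. It follows that an invocation takes time $\poly(k,b,(n+1)^d,R^{2^d})$, not counting its recursive calls. This completes the proof of Theorem~\ref{thm:estimate}.
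\qed

\section{Decomposing a $k$-tuple of PTFs by scale}\label{sec:decomp}

Throughout this section $q_1,\dots,q_k$ are degree-$d$ polynomials over $\bn$ with integer coefficients, and $f(x)=g(\sign(q_1(x)),\dots,\sign(q_k(x)))$. We write the indicator of $f=1$ as a sum of nonnegative terms to which Theorem~\ref{thm:estimate} applies, and we show that a small set of terms carries almost all of the weight.

\begin{definition}
The \emph{scale} of a real number $z\neq0$ is $\scale(z)=\lfloor\log|z|\rfloor$. We set $\scale(0)=-\infty$.
\end{definition}

The second part of this plan rests on the following lemma, which is proved in Section~\ref{sec:scales}. Its bound involves neither $n$ nor the coefficients.

\begin{lemma}[Few likely scales]\label{lem:scales}
Let $q$ be a real degree-$d$ polynomial over $\bn$ and let $r\ge1$ be an integer. At most $108(r+1)^{4d}$ values $\kappa$ satisfy
\[
2^{-r}<\Pr_x[\scale(q(x))=\kappa]\le2^{1-r}.
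\]
\end{lemma}

\subsection{A partition of unity.}

Let $\cA=\{0,\pm1,\pm2,\pm4,\pm8,\dots\}$. For $a\in\cA$ define
\begin{equation}\label{eq:hat}
h_a(z)=
\begin{cases}
T(z-a)&\text{if }|a|\le1,\\[3pt]
T\Bigl(\dfrac{z-a}{|a|/2}\Bigr)+\dfrac12\,T\Bigl(\dfrac{z-3a/2}{|a|/2}\Bigr)&\text{if }|a|\ge2.
\end{cases}
\end{equation}

\begin{claim}\label{claim:hat}
For every integer $z$, the numbers $h_a(z)$, $a\in\cA$, are nonnegative and sum to 1. If $h_a(z)>0$ then either $a=z=0$, or $az>0$ and $|a|\in\{2^{\scale(z)},2^{\scale(z)+1}\}$. In both cases $\sign(a)=\sign(z)$.
\end{claim}

\begin{proof}
Since $h_{-a}(-z)=h_a(z)$, we may assume $z\ge0$. For $a\ge2$, the function $h_a$ vanishes outside $(a/2,2a)$, equals $2z/a-1$ on $[a/2,a]$, and equals $2-z/a$ on $[a,2a]$. For $|a|\le1$ it agrees on the integers with the indicator of $a$. So if $z\in\{0,1\}$, the only nonzero term is $h_z(z)=1$. If $2^\kappa\le z<2^{\kappa+1}$ with $\kappa\ge1$, the only terms that can be nonzero are $h_{2^\kappa}(z)=2-z/2^\kappa$ and $h_{2^{\kappa+1}}(z)=z/2^\kappa-1$.
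\end{proof}

For $0\le i\le k$ and a tuple $a=(a_1,\dots,a_i)\in\cA^i$, put
\[
H_a(x)=\prod_{j=1}^ih_{a_j}(q_j(x))\qquad\text{and}\qquad w(a)=\E_x[H_a(x)].
\]
We call $w(a)$ the \emph{weight} of $a$. A tuple $a\in\cA^k$ is \emph{accepting} if $g(\sign(a_1),\dots,\sign(a_k))=1$. Claim~\ref{claim:hat} and (\ref{eq:hat}) give the following properties.

\begin{enumerate}
\item[(P1)] $H_a\ge0$, and $\sum_{a\in\cA^i}H_a(x)=1$ for all $i$ and $x$. The weights of the tuples of each length sum to 1, and the weight of a tuple is at most the weight of any prefix of it.
\item[(P2)] The indicator of $f(x)=1$ equals $\sum_{a\text{ accepting}}H_a(x)$.
\item[(P3)] For $a\in\cA^i$ with $i\ge1$, $H_a(x)$ is a combination, with coefficients in $[0,1]$, of at most $2^i$ functions $K(q_1(x)-c_1,\dots,q_i(x)-c_i)$. Here $K$ is a tent kernel, and the $j$-th width and the shift $c_j$ are integers of magnitude at most $2|a_j|+1$.
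\end{enumerate}

\subsection{Few tuples carry almost all the weight.}

\begin{lemma}\label{lem:cover}
There is an absolute integer constant $C\geq1$ such that for every $0<\eta<1$ there is a set $\cC\subseteq\cA^k$ with
\[
\sum_{a\in\cA^k\setminus\cC}w(a)\le\eta\qquad\text{and}\qquad|\cC|\le\Lambda(\eta):=\lceil d\log(4/\eta)\rceil^{Cdk}.
\]
\end{lemma}

\begin{proof}
For $i\in[k]$ and $x\in\bn$, let $R_i(x)$ be the integer $r\ge1$ for which
\[
2^{-r}<\Pr[\scale(q_i(U))=\scale(q_i(x))]\le2^{1-r}.
\]
By Lemma~\ref{lem:scales}, $\Pr_x[R_i(x)=r]\le216(r+1)^{4d}2^{-r}$. The inequality $z\le2^z$, applied with $z=(r+1)/(16d)$, gives $(r+1)^{4d}\le(16d)^{4d}2^{(r+1)/4}$. Thus
\[
\E_x[2^{R_i(x)/2}]\le216(16d)^{4d}\sum_{r\ge1}2^{(1-r)/4}\le M:=1400(16d)^{4d}.
\]
By convexity, the average $\bar R=\frac1k\sum_iR_i$ also satisfies $\E[2^{\bar R/2}]\le M$. Let $L=\lceil2\log(M/\eta)\rceil$, and call $x$ \emph{typical} if $\bar R(x)\le L$. By Markov's inequality, $x$ is typical with probability at least $1-\eta$.

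Let $\cC$ consist of the tuples $a\in\cA^k$ such that $H_a(x)>0$ for some typical $x$. The sum $\sum_{a\notin\cC}H_a(x)$ is zero for typical $x$ and at most 1 for all $x$, so $\sum_{a\notin\cC}w(a)\le\eta$.

It remains to bound $|\cC|$. There are $\binom{kL}k\le(eL)^k$ tuples $(r_1,\dots,r_k)$ of positive integers with sum at most $kL$. Fix one of them. As $x$ ranges over the points with $R_i(x)=r_i$ for all $i$, the number of values taken by $(\scale(q_1(x)),\dots,\scale(q_k(x)))$ is at most
\[
\prod_{i=1}^k108(r_i+1)^{4d}\le\bigl(108(L+1)^{4d}\bigr)^k,
\]
by Lemma~\ref{lem:scales} and the AM--GM inequality. By Claim~\ref{claim:hat}, each tuple of scales accounts for at most $4^k$ members of $\cC$. Hence $|\cC|\le(1200(L+1)^{4d+1})^k$. Since $L=O(d\log(2d)+\log(1/\eta))$ and $d\log(4/\eta)\ge2$, the lemma follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:gauss}: The counting algorithm}\label{sec:count}

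\subsection{Counting over $\bn$.}

By (P2), the probability we want is the total weight of the accepting tuples. The algorithm is not told the set $\cC$ of Lemma~\ref{lem:cover}. Instead it finds all tuples whose weight exceeds a threshold, and the lemma is used only to show that this is enough.

Let $B=b+\lceil d\log(n+1)\rceil$, so that $|q_i(x)|<2^B$ for all $i$ and $x$. Let $\cA_B=\{a\in\cA:|a|\le2^B\}$, a set of size $2B+3$. By Claim~\ref{claim:hat}, a tuple with an entry outside $\cA_B$ has weight zero.

\begin{framed}
\noindent{\bf Count}

\smallskip
\noindent{\bf Input:} $g$, $q_1,\dots,q_k$ and $\eps$ as in Theorem~\ref{thm:main}.

\noindent{\bf Output:} a $\pm\eps$ approximation to $\Pr_x[f(x)=1]$.

\begin{enumerate}
\item Set $\Lambda=\Lambda(\eps/4)$, $\theta=\eps/(4\Lambda)$ and $\gamma=\eps\theta/4$. Let $\cL_0$ contain only the empty tuple.
\item For $i=1,\dots,k$, and for each tuple $a$ obtained by appending an element of $\cA_B$ to a member of $\cL_{i-1}$:
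\begin{enumerate}
\item Expand $H_a$ as in (P3) and run {\bf Estimate} on each term with accuracy $\gamma/2^k$. This gives $\widetilde w(a)$ with $|\widetilde w(a)-w(a)|\le\gamma$.
\item Put $a$ in $\cL_i$ if $\widetilde w(a)\ge3\theta/4$.
\end{enumerate}
\item Output the minimum of 1 and the sum of $\widetilde w(a)$ over the accepting $a\in\cL_k$.
\end{enumerate}
\end{framed}

\noindent{\bf Proof of Theorem~\ref{thm:main}.}
We have $\gamma\le\theta/4$. So for $i\ge1$ every member of $\cL_i$ has weight at least $\theta/2$, and (P1) gives $|\cL_i|\le2/\theta$. Conversely, suppose that $a\in\cA^k$ has $w(a)\ge\theta$. Then each prefix of $a$ has weight at least $\theta$, and by induction on $i$ its prefix of length $i$ is placed in $\cL_i$. So every $k$-tuple outside $\cL_k$ has weight less than $\theta$. Taking $\cC$ from Lemma~\ref{lem:cover} with $\eta=\eps/4$, we get
\[
\sum_{a\in\cA^k\setminus\cL_k}w(a)\le\sum_{a\in\cA^k\setminus\cC}w(a)+|\cC|\,\theta\le\frac\eps4+\frac\eps4 .
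\]
The errors in the values $\widetilde w(a)$, $a\in\cL_k$, add up to at most $(2/\theta)\gamma=\eps/2$. By (P2), the output is within $\eps$ of $\Pr_x[f(x)=1]$.

The algorithm makes at most $k\cdot(2/\theta)\cdot(2B+3)\cdot2^k$ calls to {\bf Estimate}. Each has $O(B)$-bit inputs and accuracy $\eps^2/(2^{k+4}\Lambda)$. Since $2^k\le\Lambda$, Theorem~\ref{thm:estimate} bounds the total time by $\poly(b)\cdot(n\Lambda/\eps)^{O(2^d)}$. As $\Lambda=(d\log(1/\eps))^{O(dk)}$, this is (\ref{eq:time}).
\qed

\subsection{Counting over Gaussians.}

\noindent{\bf Proof of Theorem~\ref{thm:gauss}.}
Let $M=\lceil36nkd/\eps\rceil$. Let $S_1,\dots,S_n$ be independent, each equal to $1/M$ times a sum of $M^2$ uniform signs. We replace the Gaussian coordinates by the $S_j$ one at a time.

Fix all coordinates other than the $j$-th. Each $q_i$ becomes a univariate polynomial that is identically zero or has at most $d$ roots. So $\R$ is partitioned into at most $2kd+1\le3kd$ intervals, some of them single points, on each of which $f$ is constant. By Theorem~\ref{thm:be}, the probabilities that $S_j$ and $N(0,1)$ give to an interval differ by at most $6/M$. Hence one replacement changes $\Pr[f=1]$ by at most $18kd/M$, and all $n$ replacements change it by at most $\eps/2$.

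The functions $M^dq_i(S_1,\dots,S_n)$ are degree-$d$ polynomials in $nM^2$ uniform signs. Their coefficients are integers of $b+O(d\log(nM))$ bits, and they can be written out in time $\poly(b)\cdot(nM)^{O(d)}$. We apply Theorem~\ref{thm:main} to them with error $\eps/2$. The additional factor $(kd)^{O(2^d)}$ in the running time is absorbed by the last factor of (\ref{eq:time}).
\qed

\section{A pseudorandom generator: Proof of Theorem~\ref{thm:prg}}\label{sec:prg}

We say that a random string $X$ \emph{$\delta$-fools degree-$d$ phases} if
\[
\bigl|\E[e^{\ii p(X)}]-\E[e^{\ii p(U)}]\bigr|\le\delta
\]
for every real polynomial $p$ of degree $d$. If $X$ has this property then so does $y\odot X$ for every fixed $y$, because $x\mapsto p(y\odot x)$ also has degree $d$. The main work of this section is to prove the following theorem.

\begin{theorem}\label{thm:phases}
Let $n=2^\ell$ and let $1/\delta$ be a power of 2. There is an explicit generator with output in $\bn$ that $\delta$-fools degree-$d$ phases and has seed length at most $12^d\binom{\ell+d}d\log(16n^2/\delta)$.
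\end{theorem}

We first explain why this suffices.

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:prg} using Theorem~\ref{thm:phases}.}
By padding, assume that $n$ is a power of 2. We may also assume that the $q_i$ have integer coefficients. Indeed, adding a small positive constant to $q_i$ removes its zeros on the cube without changing any sign, after which we can round the coefficients to rationals and clear denominators.

Let $\cC$ be given by Lemma~\ref{lem:cover} with $\eta=\eps/2$. Let $\delta$ be the largest power of 2 that is at most $\eps/(2^{k+1}\Lambda(\eps/2))$, and let $X$ be the output of the generator of Theorem~\ref{thm:phases}. By Fact~\ref{fact:tent}, each of the functions $K(q_1(x)-c_1,\dots,q_k(x)-c_k)$ in (P3) is an average of functions $e^{\ii p(x)}$ with $p$ of degree $d$. Hence $|\E[H_a(X)]-w(a)|\le2^k\delta$ for every $a\in\cA^k$. By (P1) and (P2),
\[
\Pr[f(X)=1]\ge\sum_{a\in\cC\text{ accepting}}\E[H_a(X)]\ge\sum_{a\in\cC\text{ accepting}}w(a)-\frac\eps2\ge\Pr[f(U)=1]-\eps .
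\]
The same argument applied to $-g$ gives the opposite bound. Finally, $\log(1/\delta)=O(\log(1/\eps)+dk\log(d\log(1/\eps)))$, which yields the stated seed length.
\qed

\subsection{The construction.}

Set $\delta_d=\delta$, and for $r=d,\dots,1$ set
\[
\delta_{r-1}=(\delta_r/(4n))^2\qquad\text{and}\qquad m_r=(2n/\delta_r)^2.
\]
Each $m_r$ is a power of 2, and we identify $[m_r]$ with $\{0,1\}^{\log m_r}$. For $0\le r\le d$ and $0\le j\le\ell$ we define a generator $G_{r,j}$ with $2^j$ output bits, intended for degree $r$. Its seed length is denoted by $s(r,j)$.

\begin{framed}
\noindent{\bf The generators $G_{r,j}$}

\begin{enumerate}
\item $G_{0,j}$ has an empty seed and outputs the all-ones string.
\item For $r\ge1$, the seed of $G_{r,j}$ is $(\pi_1,\dots,\pi_j,u)$. Here $u\in[m_r]$, and
\[
\pi_{i+1}:[m_r]\to[m_r]\times[m_r]\times\{0,1\}^{s(r-1,i)}
\]
is a member of the pairwise independent family of Section~\ref{sec:prelim}, for $0\le i<j$.
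\item $G_{r,0}(u)=(-1)^u$.
\item Writing $\pi=(\pi_1,\dots,\pi_j)$ and $(u',u'',\xi)=\pi_{j+1}(u)$,
\[
G_{r,j+1}(\pi,\pi_{j+1},u)=\bigl(G_{r,j}(\pi,u'),\ \ G_{r,j}(\pi,u'')\odot G_{r-1,j}(\xi)\bigr).
\]
\end{enumerate}
\end{framed}

The generator of Theorem~\ref{thm:phases} is $G_{d,\ell}$. Evaluating a generator at level $j+1$ takes one hash evaluation and three evaluations at level $j$. There are thus $O(3^\ell)=\poly(n)$ evaluations in all, and $G_{d,\ell}$ is explicit.

\subsection{Proof of Theorem~\ref{thm:phases}.}

The induction needs a stronger property than fooling: for most choices of the hash functions, averaging over $u$ alone already gives a good estimate. For $r\ge1$ define
\[
\sigma(r,j)=\sup_{p}\Bigl(\E_\pi\Bigl[\bigl|\E_u[e^{\ii p(G_{r,j}(\pi,u))}]-\E[e^{\ii p(U)}]\bigr|^2\Bigr]\Bigr)^{1/2},
\]
where $p$ ranges over real degree-$r$ polynomials in $2^j$ variables, and set $\sigma(0,j)=0$. Then $G_{r,j}$ fools degree-$r$ phases with error $\sigma(r,j)$. For $r\geq1$ this follows from Cauchy--Schwarz, and for $r=0$ the phases are constant. Also $\sigma(r,0)=0$, since $m_r$ is even.

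\begin{lemma}\label{lem:double}
For $1\le r\le d$ and $0\le j<\ell$,
\[
\sigma(r,j+1)\le2\sigma(r,j)+m_r^{-1/2}+2\,\sigma(r-1,j)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix a degree-$r$ polynomial $p(x,y)$, where $x,y\in\bits^{2^j}$, and let $\phi=e^{\ii p}$. Given $\pi=(\pi_1,\dots,\pi_j)$, let $X$ and $X'$ be independent copies of $G_{r,j}(\pi,u)$ for uniform $u$. Let $W$ be the output of $G_{r-1,j}$ on an independent uniform seed, and put $Z=X'\odot W$. Below, expectations without a subscript are taken with $\pi$ fixed, and $\|\cdot\|$ is the $L^2$ norm over the choice of $(\pi,\pi_{j+1})$. We must bound $\|E_1+E_2+E_3\|$, where
\begin{align*}
E_1&=\E_u[\phi(G_{r,j+1}(\pi,\pi_{j+1},u))]-\E[\phi(X,Z)],\\
E_2&=\E[\phi(X,Z)]-\E[\phi(U,Z)],\\
E_3&=\E[\phi(U,Z)]-\E[\phi(U,U')].
\end{align*}

\emph{The first term.} Fix $\pi$. Over the choice of $\pi_{j+1}$, the $m_r$ values $\phi(G_{r,j+1}(\pi,\pi_{j+1},u))$ are pairwise independent. Each has modulus 1 and mean $\E[\phi(X,Z)]$. Hence $\|E_1\|\le m_r^{-1/2}$.

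\emph{The second term.} Let $F(y)=\E[\phi(X,y)]-\E[\phi(U,y)]$, so that $E_2=\E[F(Z)]$. We can write $F(y)=\sum_xc(x)\phi(x,y)$, where $c(x)=\Pr[X=x]-\Pr[U=x]$ depends on $\pi$ and satisfies $\sum_x|c(x)|\le2$. Then
\[
|F(y)|^2=\sum_{x,x'}c(x)c(x')\,e^{\ii(p(x,y)-p(x',y))}.
\]
By Claim~\ref{claim:drop}, each exponent has degree $r-1$ in $y$. For \emph{every} $\pi$ the string $Z$ fools degree-$(r-1)$ phases with error $\sigma(r-1,j)$, since it does so conditioned on each value of $X'$. Thus for every $\pi$,
\[
|E_2|^2\le\E[|F(Z)|^2]\le\E[|F(U')|^2]+4\sigma(r-1,j).
\]
For each fixed $y$, the definition of $\sigma(r,j)$ applied to $p(\cdot,y)$ gives $\E_\pi[|F(y)|^2]\le\sigma(r,j)^2$. So $\|E_2\|^2\le\sigma(r,j)^2+4\sigma(r-1,j)$, and $\|E_2\|\le\sigma(r,j)+2\sigma(r-1,j)^{1/2}$.

\emph{The third term.} Since $U'\odot W$ is uniform, $E_3$ is an average, over values $(x,z)$ of $(U,W)$, of
\[
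\E[\phi(x,X'\odot z)]-\E[\phi(x,U'\odot z)].
\]
The distribution of $(U,W)$ does not depend on $\pi$, and $y\mapsto p(x,y\odot z)$ has degree $r$. So each of these differences has norm at most $\sigma(r,j)$, and therefore $\|E_3\|\le\sigma(r,j)$.

The lemma follows by the triangle inequality.
\end{proof}

We claim that $\sigma(r,j)\le(2^j-1)\delta_r/n$ for all $r$ and $j$. This holds when $r=0$ or $j=0$. In the inductive step we have $\sigma(r-1,j)\le\delta_{r-1}$, and $m_r^{-1/2}=2\sqrt{\delta_{r-1}}=\delta_r/(2n)$. So Lemma~\ref{lem:double} gives $\sigma(r,j+1)\le2\sigma(r,j)+\delta_r/n$, which proves the claim. In particular $\sigma(d,\ell)\le\delta$.

We turn to the seed length. The quantity $16n^2/\delta_r$ is squared each time $r$ decreases by 1, and $m_r\le(16n^2/\delta_r)^2$. Hence $\log m_r\le\lambda:=2^d\log(16n^2/\delta)$ for all $r\ge1$. It follows that
\begin{equation}\label{eq:seed}
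s(r,j)=\log m_r+\sum_{i<j}2\bigl(2\log m_r+s(r-1,i)\bigr)\le4(j+1)\lambda+2\sum_{i<j}s(r-1,i).
\end{equation}
For $r\ge1$, both $j+1$ and $\sum_{i<j}\binom{r-1+i}{r-1}$ are at most $\binom{r+j}r$, and $4+2\cdot6^{r-1}\le6^r$. Starting from $s(0,j)=0$, induction on $r$ gives $s(r,j)\le6^r\lambda\binom{r+j}r$. Taking $r=d$ and $j=\ell$ proves Theorem~\ref{thm:phases}.
\qed

\begin{remark}
Lemma~\ref{lem:double} uses $G_{r-1,j}$ only through its error on degree-$(r-1)$ phases. Gopalan, Kane and Meka \cite{GKM18} give an explicit generator that fools every product $\prod_if_i(x_i)$ of complex functions with $|f_i|\le1$, with error $\delta$ and seed length $O(\log(n/\delta)(\log\log(n/\delta))^2)$. Degree-1 phases are such products, so their generator can serve as $G_{1,j}$. Solving (\ref{eq:seed}) from this starting point, for fixed $d$, gives Theorem~\ref{thm:prg} with seed length $O(\log^{d-1}n\cdot L\log^2L)$, where $L=\log(n/\eps)+k\log\log(1/\eps)$.
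\end{remark}

\section{Few likely scales: Proof of Lemma~\ref{lem:scales}}\label{sec:scales}

\subsection{Polynomials in few variables.}

We start with a bound that depends on the number of variables but counts all scales, likely or not.

\begin{claim}\label{claim:few}
If $q$ is a real degree-$d$ polynomial over $\bits^t$, then $\scale(q(z))$ takes at most $9(t+1)^{2d}$ values.
\end{claim}

\begin{proof}
Let $D=(t+1)^d$. Suppose that $z^1,\dots,z^N$ are points at which the scales of $q$ are finite, strictly decreasing, and all of the same parity. Then $|q(z^j)|>2|q(z^{j+1})|>0$ for each $j<N$. So in any nontrivial combination of the numbers $q(z^j)$ with coefficients in $\{-1,0,1\}$, the first nonzero term outweighs all the rest. The $2^N$ sums $\sum_{j\in J}q(z^j)$, $J\subseteq[N]$, are therefore distinct.

On the other hand, such a sum is determined by the integers $\sum_{j\in J}\chi(z^j)$, where $\chi$ ranges over the at most $D$ monomials of degree at most $d$. These integers lie in $[-N,N]$, and hence $2^N\le(2N+1)^D$. Since $\log(2N+1)\le2\sqrt N$ for $N\geq1$, we get $N\le4D^2$. Allowing for both parities and for the scale $-\infty$, there are at most $8D^2+1\le9D^2$ values.
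\end{proof}

\subsection{Passing to a random embedded cube.}

We now prove Lemma~\ref{lem:scales}. Let $\kappa_1,\dots,\kappa_N$ be the values described in the lemma, and assume $N\ge1$. Let $A_j=\{x:\scale(q(x))=\kappa_j\}$ have measure $\mu_j\in(2^{-r},2^{1-r}]$, and put $\mu=\sum_j\mu_j$. Set $t=r^2$ and $S=9(r+1)^{4d}$, and note that $S\ge9(t+1)^{2d}$.

Choose $x\in\bn$ and a map $c:[n]\to[t]$ uniformly and independently. For $z\in\bits^t$ define $x^z\in\bn$ by $x^z_i=x_iz_{c(i)}$, and let
\[
\alpha_j=\Pr_z[x^z\in A_j].
\]
This is a random variable depending on $(x,c)$, with mean $\mu_j$. For each $(x,c)$, the function $z\mapsto q(x^z)$ is a degree-$d$ polynomial over $\bits^t$. By Claim~\ref{claim:few}, at most $S$ of the $\alpha_j$ are nonzero. Jensen's inequality and Cauchy--Schwarz now give
\begin{equation}\label{eq:collide}
\mu^2\le\E\Bigl[\Bigl(\sum_j\alpha_j\Bigr)^2\Bigr]\le S\sum_j\E[\alpha_j^2].
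\end{equation}

\begin{claim}\label{claim:second}
For each $j$ we have $\E[\alpha_j^2]\le6\mu_j^2$.
\end{claim}

\begin{proof}
With $z,z'$ independent and uniform in $\bits^t$,
\[
\E[\alpha_j^2]=\E_{z,z'}\Bigl[\Pr_{x,c}[x^z\in A_j\text{ and }x^{z'}\in A_j]\Bigr].
\]
Fix $z$ and $z'$, and let $\rho=\langle z,z'\rangle/t$. The string $x^z$ is uniform for each $c$, so it is independent of $c$. The products $x^z_ix^{z'}_i=z_{c(i)}z'_{c(i)}$ depend only on $c$, and they are independent with mean $\rho$. Thus $(x^z,x^{z'})$ is $\rho$-correlated. By Theorem~\ref{thm:sse} and the bound $\mu_j>2^{-r}$, the inner probability is at most
\[
\mu_j^{2/(1+|\rho|)}\le\mu_j^{2-2|\rho|}\le\mu_j^2\cdot4^{r|\rho|}.
\]
Over the choice of $z$ and $z'$, the number $\rho$ is an average of $t$ independent uniform signs. So for $\beta>0$ we have $\E[e^{\beta|\rho|}]\le2(\cosh(\beta/t))^t\le2e^{\beta^2/(2t)}$. With $\beta=r\ln4$ and $t=r^2$, this is $2e^{(\ln4)^2/2}<6$.
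\end{proof}

By (\ref{eq:collide}) and Claim~\ref{claim:second},
\[
\mu^2\le6S\sum_j\mu_j^2\le6S\cdot2^{1-r}\mu,
\]
so $\mu\le12S\cdot2^{-r}$. Since $\mu>N2^{-r}$, we conclude that $N\le12S=108(r+1)^{4d}$. This proves Lemma~\ref{lem:scales}.
\qed

\end{document}
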